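\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath, amsthm, amssymb}
\usepackage{natbib}

\numberwithin{equation}{section}
\allowdisplaybreaks

\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{corollary}[lemma]{Corollary}

\newcommand{\bbr}{{\mathbb R}}
\newcommand{\vep}{\varepsilon}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\fk}{f_{\rm KPZ}}
\newcommand{\hS}{\widehat S}

\begin{document}

\title[Relaxation in the stationary KPZ equation]{Exponential
relaxation of the Fourier modes of the stationary KPZ equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\keywords{KPZ equation, stochastic Burgers equation, two-point
function, exponential decay, Galilean invariance, local limit theorem}

\begin{abstract}
At a fixed wave number $k\neq 0$, the time correlation of the
stationary KPZ equation on the line has been predicted to decay as a
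stretched exponential. We prove that it decays exponentially. For
small $k$ the rate is at least $c|k|^{3/2}$, and this order cannot be
improved. The decay estimate extends to a dense class of nonlinear
local observables. It also implies that the rescaled two-point
function converges to the Pr\"ahofer--Spohn function uniformly,
together with all of its derivatives.
\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

Let $h$ solve the equation of \cite{kpz:1986},
\begin{equation}\label{e:kpz}
\partial_t h=\tfrac12\partial_x^2h+\tfrac12(\partial_xh)^2+\xi,
\qquad x\in\bbr,
\end{equation}
started from a Brownian motion. The slope $u=\partial_xh$ is then
stationary. Let $S(t,x)=E[u(t,x)u(0,0)]$ be its two-point function.
The spatial Fourier transform $\hS(t,k)$ is the time correlation of
the mode with wave number $k$, and this mode has been expected since
\cite{fns:1977} to relax on the time scale $|k|^{-3/2}$. The law of
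the decay beyond that scale has been disputed.
\cite{colaiori:moore:2001} and \cite{schwartz:edwards:2002} derived
from approximate theories the stretched exponential
$\exp(-c|k|t^{2/3})$, and \cite{katzav:schwartz:2004} reported
simulations of the equation in its favor. On the other hand, the
numerical evaluation of the exact scaling function by
\cite{prahofer:spohn:2004} points to an oscillating decay with the
envelope $\exp(-ct|k|^{3/2})$.

The rigorous results concern the scale $x\sim t^{2/3}$.
\cite{bqs:2011} proved that $S(t,\cdot)$ is a probability measure
spread over this scale, and \cite{gu:komorowski:2023} gave another
proof, based on its representation as the averaged law of the endpoint
of a directed polymer. The limit theorem of \cite{bcfv:2015} and the
tail bounds of \cite{corwin:ghosal:2020} identify the scaling limit of
$S$ after integration against a test function; see \cite{bfp:2014} for
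convergence in the same sense for the totally asymmetric exclusion
process. Such statements describe $\hS(t,k)$ when $t|k|^{3/2}$ stays
bounded. They give neither the behavior of a fixed mode as
$t\to\infty$ nor the value of $S$ at a point.

We settle the question of the decay law by showing that
$|\hS(t,k)|\leq C\exp(-ct|k|^{3/2})$ for all $t\geq1$ and $|k|\leq1$.
The modes with $|k|>1$ decay exponentially as well, so the stretched
exponential law fails at every wave number. For $|k|\leq 1$ a lower
bound of the same form holds after averaging $\log|\hS|$ over the wave
number. These results are in Section \ref{sec:modes}, and the facts
about \eqref{e:kpz} on which they rest are collected in Section
\ref{sec:prelim}. The mechanism is a version of the random sweeping of
\cite{kraichnan:1964}: the mean initial slope over a long interval is
Gaussian, and it translates the solution rigidly. In Section
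\ref{sec:observables} the upper bound is extended to nonlinear local
observables, whose correlations turn out to be $O(t^{-2/3})$. Finally,
in Section \ref{sec:long.times} we prove that the scaling limit of $S$
holds uniformly, with all derivatives.

\section{Preliminaries}\label{sec:prelim}

Throughout, $\xi$ is a standard space-time white noise and $B$ is an
independent two-sided standard Brownian motion with $B(0)=0$. The
letters $c$ and $C$ stand for finite positive constants that may
change from line to line. They are absolute unless stated otherwise.
Equation \eqref{e:kpz} is understood in the Hopf--Cole sense. That is,
$h(0,\cdot)=B$ and
\begin{equation}\label{e:hopf.cole}
h(t,x)=\log\int_\bbr Z_t(x,y)e^{B(y)}\,dy, \qquad t>0,
\end{equation}
where $Z_t(\cdot,y)$ is the It\^o solution of
$\partial_tZ=\frac12\partial_x^2Z+Z\xi$ started from the unit mass at
$y$. Let $p_t$ be the centered normal density with variance $t$. We
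need four known facts.

\medskip\noindent
{\bf Fact 1.} For every $t>0$ one has
$Z_t(x,y)=p_t(y-x)e^{A_t(x,y)}$, where $A_t$ is a continuous random
field, independent of $B$, whose law is invariant under all
translations of $\bbr^2$. With probability 1, the function
\eqref{e:hopf.cole} is finite and continuous in $x$, and
\begin{equation}\label{e:tp2}
Z_t(x,y)Z_t(x',y')\geq Z_t(x,y')Z_t(x',y)
\quad\text{for all $x<x'$, $y<y'$.}
\end{equation}
See \cite{akq:2014}, \cite{oconnell:warren:2016} and \cite{ajrs:2022}.
The invariance of $A_t$ expresses the invariance of $\xi$ under shifts
and shears.

\medskip\noindent
{\bf Fact 2.} For every $t>0$ the process $h(t,\cdot)-h(t,0)$ is a
two-sided standard Brownian motion. See \cite{bertini:giacomin:1997}
and \cite{funaki:quastel:2015}.

\medskip\noindent
{\bf Fact 3.} For all $t\geq1$ and $s>0$,
$$
P\bigl(|h(t,0)+t/24|>st^{1/3}\bigr)\leq Ce^{-cs^{3/2}}.
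$$
This is contained in the upper and lower tail bounds for Brownian
initial data in \cite{corwin:ghosal:2020}. A logarithmic term in their
centering has been absorbed into the constants.

\medskip\noindent
{\bf Fact 4.} Let $\ell_t=2^{1/3}t^{2/3}$. For every $y\in\bbr$ the
random variable
$$
(\ell_t/2)^{-1/2}\bigl(h(t,\ell_ty)+t/24\bigr)
$$
converges in law, as $t\to\infty$, to the Baik--Rains distribution
with parameter $y$. See \cite{bcfv:2015}. If $g(y)$ denotes the
variance of the limit, then $\fk=g''/4$ is the scaling function of
\cite{prahofer:spohn:2004}. This fact is used only in Section
\ref{sec:long.times}.

\medskip

A test function is a real, smooth function with compact support. For a
test function $\varphi$ put $u_t(\varphi)=-\int\varphi'(x)h(t,x)\,dx$.
By Fact 2, each $u_t$ is a white noise. With $t>0$ fixed, define random
probability measures
$$
Q_x(dy)=e^{-h(t,x)}Z_t(x,y)e^{B(y)}\,dy,\qquad x\in\bbr.
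$$
Let $S(t,\cdot)$ be the probability density determined by
\begin{equation}\label{e:S.def}
\int F(x)S(t,x)\,dx=E\int F(-y)\,Q_0(dy)
\end{equation}
for bounded measurable $F$, and let $\hS(t,k)=\int e^{ikx}S(t,x)\,dx$.

We recall from \cite{gu:komorowski:2023} why $S$ is the two-point
function. Let $\Phi(y)=\int_0^y\varphi$. For a functional $X$ of
$(B,\xi)$, let $D_\varphi X$ be the derivative at $\vep=0$ of
$X(B+\vep\Phi,\xi)$. If $X\in L^2$, the derivative exists and the
difference quotients are bounded, then the Cameron--Martin formula
gives
\begin{equation}\label{e:ibp}
E\bigl[u_0(\varphi)X\bigr]=E\bigl[D_\varphi X\bigr].
\end{equation}
By \eqref{e:hopf.cole}, $D_\varphi h(t,x)=\int\Phi\,dQ_x$, with
difference quotients bounded by $\sup|\Phi|$. Since $A_t$ is stationary
and $B$ has stationary increments,
$E\int\Phi\,dQ_x=\int\Phi(x-z)S(t,z)\,dz$. Taking $X=u_t(\psi)$ and
integrating by parts, we obtain
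\begin{equation}\label{e:two.point}
E\bigl[u_t(\psi)u_0(\varphi)\bigr]
=\iint\psi(x)\varphi(y)S(t,x-y)\,dx\,dy
\end{equation}
for all test functions $\varphi,\psi$.

Galilean invariance will enter through the identity
\begin{equation}\label{e:square}
p_t(y-x)e^{\theta y}=e^{\theta x+\theta^2t/2}\,p_t(y-x-\theta t),
\qquad \theta\in\bbr.
\end{equation}
Its first use is to localize the measures $Q_x$. The tilting argument
below is of the kind used by \cite{bqs:2011} and
\cite{gu:komorowski:2023}; we give it because we need a bound that is
uniform in $x$.

\begin{lemma}\label{l:localization}
For all $t\geq1$ and $w>0$,
\begin{equation}\label{e:quenched}
P\Bigl(\sup_{|x|\leq4w}Q_x\bigl(\{y:|y-x|>w\}\bigr)
>2e^{-w^2/(4t)}\Bigr)\leq Ce^{-cw^3/t^2}.
\end{equation}
Consequently,
\begin{equation}\label{e:annealed}
\int_{|x|>w}S(t,x)\,dx\leq 2e^{-w^2/(4t)}+Ce^{-cw^3/t^2}.
\end{equation}
\end{lemma}

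\begin{proof}
Apply Fact 3 with $s=w^2/(16t^{4/3})$, and apply the reflection
principle, at the level $w^2/(16t)$, to the Brownian motion of Fact 2.
This gives
\begin{equation}\label{e:height}
P\Bigl(\sup_{|x|\leq5w}|h(t,x)+t/24|>\frac{w^2}{8t}\Bigr)
\leq Ce^{-cw^3/t^2}.
\end{equation}
By Fact 1, the process
$$
h^*(z)=\log\int p_t(y-z)e^{A_t(z-w,y)+B(y)}\,dy,\qquad z\in\bbr,
$$
has the law of $h(t,\cdot)$, so it also satisfies \eqref{e:height}.
Markov's inequality and \eqref{e:square} with $\theta=w/t$ show that
\begin{align*}
Q_x\bigl((x+w,\infty)\bigr)
&\leq e^{-\theta(x+w)}\int e^{\theta y}\,Q_x(dy)\\
&=\exp\Bigl(h^*(x+w)-h(t,x)-\frac{w^2}{2t}\Bigr).
\end{align*}
Outside the exceptional events in \eqref{e:height} for $h$ and $h^*$,
this is at most $e^{-w^2/(4t)}$ for all $|x|\leq4w$. The half-line
$(-\infty,x-w)$ is treated in the same way with $\theta=-w/t$. This
proves \eqref{e:quenched}, and \eqref{e:annealed} follows by
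\eqref{e:S.def}.
\end{proof}

\section{Relaxation of the Fourier modes}\label{sec:modes}

The main result describes the decay of $\hS(t,k)$ with no restriction
on the size of $t|k|^{3/2}$. Put
$$
\omega(k)=\min\bigl(|k|^{3/2},|k|^{4/3}\bigr),\qquad k\in\bbr.
$$

\begin{theorem}\label{t:modes}
There are absolute constants $c,C\in(0,\infty)$ such that the
following holds for every $t\geq1$.

(a) \ For all $k\in\bbr$,
\begin{equation}\label{e:upper}
|\hS(t,k)|\leq Ce^{-ct\omega(k)}.
\end{equation}

(b) \ For all $0<k\leq1$,
\begin{equation}\label{e:lower}
\frac1k\int_0^k\log|\hS(t,q)|\,dq\geq-C\bigl(1+tk^{3/2}\bigr).
\end{equation}

\medskip

In particular, the relaxation rate
$\gamma(k)=\liminf_{t\to\infty}t^{-1}\log\bigl(1/|\hS(t,k)|\bigr)$ is
positive for every $k\neq0$, and for $0<k\leq1$
\begin{equation}\label{e:rate}
\gamma(k)\geq ck^{3/2},\qquad
\frac1k\int_0^k\gamma(q)\,dq\leq Ck^{3/2}.
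\end{equation}
\end{theorem}

The average in part (b) allows for real zeros of $\hS(t,\cdot)$, which
the computations of \cite{prahofer:spohn:2004} lead one to expect. We
do not claim that the exponent $4/3$ for $|k|>1$ is optimal.

\begin{proof}
For part (a) we approximate $Q_0$ by a random measure that contains an
independent Gaussian shift. Part (b) will follow from analyticity in
the wave number.

\medskip

{\bf Step 1} \ Fix $w>0$ and let
$$
W=\frac{B(3w)-B(-3w)}{6w},\qquad b(y)=B(y)-Wy,\quad |y|\leq3w.
$$
The variable $W$ is centered normal with variance $1/(6w)$. Since
$E[B(y)W]=y/(6w)$ for $|y|\leq3w$, the process $b$ is independent of
$W$. We have $b(3w)=b(-3w)$, so $b$ extends to a continuous function on
$\bbr$ with period $6w$. The extension is a centered Gaussian process
with
$$
E\bigl(b(y+d)-b(y)\bigr)^2=d\Bigl(1-\frac d{6w}\Bigr),
\qquad y\in\bbr,\ 0\leq d\leq6w.
$$
Indeed, this is a direct computation when both points lie in
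$[-3w,3w]$, and the right hand side is unchanged when $d$ is replaced
by $6w-d$. Thus $b$ has stationary increments. By Fact 1, the process
$$
V(y)=A_t(0,y)+b(y),\qquad y\in\bbr,
$$
has stationary increments and is independent of $W$.

Let $Q'$ be the random probability measure on $[Wt-2w,Wt+2w]$ with
density proportional to $p_t(y-Wt)e^{V(y)}$. Then
$\int e^{-iky}Q'(dy)=e^{-ikWt}\zeta$, where
$$
\zeta=\frac{\int_{-2w}^{2w}e^{-ikz}p_t(z)e^{V(Wt+z)-V(Wt)}\,dz}
{\int_{-2w}^{2w}p_t(z)e^{V(Wt+z)-V(Wt)}\,dz}\,.
$$
The conditional law of $V(Wt+\cdot)-V(Wt)$ given $W$ does not depend on
$W$. Hence $\zeta$ is independent of $W$, and $|\zeta|\leq1$.
Therefore
\begin{equation}\label{e:gaussian}
\Bigl|E\int e^{-iky}Q'(dy)\Bigr|\leq\bigl|Ee^{-ikWt}\bigr|
=e^{-k^2t^2/(12w)}.
\end{equation}

\medskip

{\bf Step 2} \ Suppose that $|W|t\leq w$. The interval
$[Wt-2w,Wt+2w]$ then contains $[-w,w]$ and is contained in
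$[-3w,3w]$. On it $B(y)=b(y)+Wy$, so by \eqref{e:square} the measure
$Q'$ is $Q_0$ conditioned on this interval. It follows that
$$
\Bigl|\int e^{-iky}Q_0(dy)-\int e^{-iky}Q'(dy)\Bigr|
\leq2Q_0\bigl(\{y:|y|>w\}\bigr).
$$
The left hand side never exceeds 2, and
$P(|W|t>w)\leq2e^{-3w^3/t^2}$. Taking expectations and using
\eqref{e:S.def}, \eqref{e:annealed} and \eqref{e:gaussian}, we find
that for every $w>0$
\begin{equation}\label{e:three.terms}
|\hS(t,k)|\leq e^{-k^2t^2/(12w)}+4e^{-w^2/(4t)}+Ce^{-cw^3/t^2}.
\end{equation}
For $k\neq0$ choose
\begin{equation}\label{e:w}
w=\begin{cases}
t|k|^{1/2}&\text{if $|k|\leq1$},\\
t|k|^{2/3}&\text{if $|k|>1$}.
\end{cases}
\end{equation}
In both cases
\begin{equation}\label{e:w.bounds}
\frac{k^2t^2}{w}=t\omega(k),\qquad
\frac{w^2}{t}\geq t\omega(k),\qquad
\frac{w^3}{t^2}\geq t\omega(k).
\end{equation}
Now \eqref{e:three.terms} gives \eqref{e:upper}. The case $k=0$ is
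trivial, so part (a) is proved.

\medskip

{\bf Step 3} \ By \eqref{e:annealed}, $\hS(t,\cdot)$ extends to an
entire function. We bound it near the origin. Let $0<\theta\leq2$ and
$w_0=Lt\theta^{1/2}$, where $L$ is an absolute constant. If $L$ is
large enough, then for $w\geq w_0$ both $w^2/(4t)$ and $cw^3/t^2$ are
at least $2\theta w$, where $c$ is the constant in \eqref{e:annealed}.
Hence
$$
\int e^{\theta|x|}S(t,x)\,dx
\leq e^{\theta w_0}+C\int_{w_0}^\infty\theta e^{-\theta w}\,dw
\leq e^{Lt\theta^{3/2}}+C.
$$
Given $0<k\leq1$, take $\theta=2k$. We conclude that, with
$M=C(1+tk^{3/2})$, the function
$$
v(z)=M-\log|\hS(t,2kz)|
$$
is nonnegative on the closed unit disk. Also, $v(0)=M$.

Let $a_1,a_2,\ldots$ be the finitely many zeros of $\hS(t,2k\,\cdot)$
in the open unit disk, repeated according to multiplicity. By the
Poisson--Jensen formula,
$$
v(z)=H(z)+\sum_j\Gamma(z,a_j),\qquad
\Gamma(z,a)=\log\Bigl|\frac{1-\bar az}{z-a}\Bigr|,
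$$
where $H$, the Poisson integral of the boundary values of $v$, is
nonnegative and harmonic. Harnack's inequality gives $H(x)\leq3H(0)$
for $0\leq x\leq1/2$. Moreover,
$$
\int_0^{1/2}\Gamma(x,a)\,dx\leq C\,\Gamma(0,a),\qquad 0<|a|<1.
$$
For $|a|\leq3/4$ this holds because the integral is bounded and
$\Gamma(0,a)\geq\log(4/3)$. For $|a|>3/4$ it is Harnack's inequality in
the disk of radius $3/4$. Summing, we get $\int_0^{1/2}v(x)\,dx\leq CM$.
Since $-\log|\hS(t,2kx)|\leq v(x)$, this proves \eqref{e:lower}.

The positivity of $\gamma$ and the first inequality in \eqref{e:rate}
follow from part (a). Since $|\hS(t,q)|\leq1$ for real $q$, the second
inequality follows from part (b) and Fatou's lemma.
\end{proof}

\section{Nonlinear observables}\label{sec:observables}

Exponential relaxation is not special to linear functions of the
slope. By a {\it trigonometric observable} we mean a finite linear
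combination of functions $u\mapsto e^{iu(\varphi)}$, where $\varphi$ is
a test function. These observables form an algebra that is dense in the
$L^2$ space of white noise. Write
$(\tau_xu)(\psi)=u\bigl(\psi(\cdot-x)\bigr)$, and for two such
observables $F$ and $G$ let
$$
R_{F,G}(t,x)=E\bigl[F(u_0)G(\tau_xu_t)\bigr]
-E\bigl[F(u_0)\bigr]E\bigl[G(\tau_xu_t)\bigr].
$$

\begin{theorem}\label{t:observables}
There is an absolute constant $c>0$ with the following property. For
any trigonometric observables $F$ and $G$ there is $C_{F,G}<\infty$
such that, for every $t\geq1$, the function $R_{F,G}(t,\cdot)$ is
integrable and
\begin{equation}\label{e:obs.modes}
\Bigl|\int e^{ikx}R_{F,G}(t,x)\,dx\Bigr|\leq C_{F,G}\,e^{-ct\omega(k)},
\qquad k\in\bbr.
\end{equation}
Furthermore,
\begin{equation}\label{e:obs.sup}
\sup_{x\in\bbr}|R_{F,G}(t,x)|\leq C_{F,G}\,t^{-2/3}.
\end{equation}
\end{theorem}

\begin{proof}
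The function $R_{F,G}(t,\cdot)$ is continuous, and
$\int e^{-ct\omega(k)}dk\leq Ct^{-2/3}$ for $t\geq1$. So
\eqref{e:obs.sup} will follow from \eqref{e:obs.modes} by Fourier
inversion. By linearity we may take $F(u)=e^{iu(\varphi)}$ and
$G(u)=e^{iu(\psi)}$, with $\varphi$ and $\psi$ supported in $[-r,r]$.
In the rest of the proof $C$ may depend on $\varphi$ and $\psi$. We
abbreviate $G_x=G(\tau_xu_t)$.

\medskip

{\bf Step 1} \ We express the Fourier transform through a bounded
random variable. With $\Phi$ as in Section \ref{sec:prelim}, put
\begin{align*}
m(x)&=\int\Phi\,dQ_x
=\Phi(-r)+\int\varphi(y)Q_x\bigl((y,\infty)\bigr)\,dy,\\
n(x)&=-\int\psi'(x'-x)m(x')\,dx'.
\end{align*}
Then $D_\varphi G_x=iG_xn(x)$. By \eqref{e:ibp},
$$
\frac d{ds}E\Bigl[e^{isu_0(\varphi)+s^2\|\varphi\|_2^2/2}G_x\Bigr]
=iE\Bigl[e^{isu_0(\varphi)+s^2\|\varphi\|_2^2/2}D_\varphi G_x\Bigr].
$$
Integration over $0\leq s\leq1$ yields
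\begin{equation}\label{e:cov}
R_{F,G}(t,x)=-\int_0^1e^{-(1-s^2)\|\varphi\|_2^2/2}\,
E\bigl[e^{isu_0(\varphi)}G_xn(x)\bigr]\,ds.
\end{equation}
By \eqref{e:tp2}, the density of $Q_{x'}$ with respect to $Q_x$ is
nondecreasing if $x<x'$. Therefore $Q_x((y,\infty))$ is nondecreasing
in $x$ for every $y$. It follows that the total variation of $m$ is at
most $\|\varphi\|_1$, and that
$$
\int|n(x)|\,dx\leq K:=\|\varphi\|_1\|\psi\|_1.
$$
In particular, $R_{F,G}(t,\cdot)$ is integrable. The random variable
$$
\Xi=\int e^{ikx}G_xn(x)\,dx
$$
satisfies $|\Xi|\leq K$, and by \eqref{e:cov} it remains to prove that
\begin{equation}\label{e:goal}
\bigl|E\bigl[e^{isu_0(\varphi)}\Xi\bigr]\bigr|\leq Ce^{-cN},
\qquad 0\leq s\leq1,
\end{equation}
where $N=t\omega(k)$.

We may assume that $N$ exceeds a large constant depending on $\varphi$
and $\psi$, since otherwise \eqref{e:goal} follows from $|\Xi|\leq K$.
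Define $w$ by \eqref{e:w} and put $\delta=2e^{-w^2/(4t)}$. For
$t,N\geq1$ we have $w\geq N^{1/3}$, $|k|t\geq N^{3/4}$ and
$w^2/t\geq N$. So we may assume that
\begin{equation}\label{e:large}
w\geq\max(3r,1),\qquad \delta\leq\tfrac12,\qquad
|k|t\geq2\bigl(\|\varphi\|_1+\|\psi\|_1\bigr).
\end{equation}

\medskip

{\bf Step 2} \ We construct a version of $\Xi$ in a moving frame. This
time let
$$
W=\frac{B(5w)-B(-5w)}{10w},\qquad b(y)=B(y)-Wy,\quad|y|\leq5w.
$$
As before, $W$ is independent of $b$; its variance is $1/(10w)$. Put
$\tilde A(z,y)=A_t(z-Wt,y)$. By Fact 1, the conditional law of
$\tilde A$ given $B$ is the law of $A_t$. Hence the pair $(\tilde A,b)$
is independent of $W$. For $|z|\leq3w$ define
\begin{align*}
\tilde h(z)&=\log\int_{z-2w}^{z+2w}p_t(y-z)e^{\tilde A(z,y)+b(y)}\,dy,\\
\tilde m(z)&=e^{-\tilde h(z)}\int_{z-2w}^{z+2w}\Phi(y)
p_t(y-z)e^{\tilde A(z,y)+b(y)}\,dy.
\end{align*}
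For $z$ in the interval $I=[-8w/3,8w/3]$ we have
$[z-r,z+r]\subseteq[-3w,3w]$, and we may set
$$
\tilde G_z=\exp\Bigl(-i\int\psi'(z'-z)\tilde h(z')\,dz'\Bigr),\qquad
\tilde n(z)=-\int\psi'(z'-z)\tilde m(z')\,dz'.
$$
The random variable
$$
\tilde\Xi=\int_Ie^{ikz}\tilde G_z\tilde n(z)\,dz
$$
is a function of $(\tilde A,b)$.

\medskip

{\bf Step 3} \ We compare $\Xi$ and $\tilde\Xi$ on the event
$$
\Omega_0=\Bigl\{|W|t\leq w,\ \
\sup_{|x|\leq4w}Q_x\bigl(\{y:|y-x|>w\}\bigr)\leq\delta\Bigr\}.
$$
By Lemma \ref{l:localization}, the normal tail bound and
\eqref{e:w.bounds}, $P(\Omega_0^c)\leq Ce^{-cN}$.

Suppose that $\Omega_0$ occurs. Let $|z|\leq3w$ and $x=z-Wt$. Then
$|x|\leq4w$, and $[z-2w,z+2w]$ contains $[x-w,x+w]$. For
$|y-z|\leq2w$, the identity \eqref{e:square} gives
$$
Z_t(x,y)e^{B(y)}=e^{Wx+W^2t/2}\,p_t(y-z)e^{\tilde A(z,y)+b(y)}.
$$
Since $Q_x$ puts mass at least $1-\delta$ on $[z-2w,z+2w]$, we obtain
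$$
\bigl|h(t,x)-Wx-W^2t/2-\tilde h(z)\bigr|\leq2\delta,\qquad
|m(x)-\tilde m(z)|\leq\|\varphi\|_1\delta.
$$
Write $a_\varphi=\int\varphi$ and $a_\psi=\int\psi$. For $z\in I$ and
$x=z-Wt$ it follows that
$$
\bigl|G_x-e^{iWa_\psi}\tilde G_z\bigr|\leq C\delta,\qquad
|n(x)-\tilde n(z)|\leq C\delta.
$$
Note also that $|n|\leq C$.

If $z\notin I$, then $|x|\geq5w/3$, and $n(x)$ involves only the values
of $m$ on $\{|x'|\geq4w/3\}$. By the monotonicity in Step 1, the
variation of $m$ on $[4w/3,\infty)$ is at most
$$
\|\varphi\|_1\,Q_{4w/3}\bigl((-\infty,w/3]\bigr)
\leq\|\varphi\|_1\delta.
$$
The same bound holds on $(-\infty,-4w/3]$. So these $x$ contribute at
most $2K\delta$ to $\Xi$. Altogether,
\begin{equation}\label{e:compare}
\bigl|\Xi-e^{iW(a_\psi-kt)}\tilde\Xi\bigr|\leq Cw\delta
\quad\text{on $\Omega_0$}.
\end{equation}

\medskip

{\bf Step 4} \ Let $\Xi^*$ be the point nearest to $\tilde\Xi$ in the
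closed disk of radius $K$ centered at 0. The projection onto this disk
is a contraction, commutes with rotations and fixes $\Xi$. Therefore
\eqref{e:compare} remains true with $\Xi^*$ in place of $\tilde\Xi$.
Now
$$
u_0(\varphi)=Wa_\varphi-\int\varphi'(y)b(y)\,dy,
$$
and $(\Xi^*,b)$ is independent of $W$. Integrating over $W$ first, we
get
$$
\bigl|E\bigl[e^{isu_0(\varphi)}\Xi\bigr]\bigr|
\leq K\exp\Bigl(-\frac{(kt-a_\psi-sa_\varphi)^2}{20w}\Bigr)
+Cw\delta+2KP(\Omega_0^c).
$$
By \eqref{e:large} and \eqref{e:w.bounds}, the first term is at most
$Ke^{-N/80}$. Since $w^3/t^2\geq1$, we have $w\leq(w^2/t)^2$, and so
$w\delta\leq Ce^{-w^2/(8t)}\leq Ce^{-N/8}$. The last term was bounded
in Step 3. This establishes \eqref{e:goal}.
\end{proof}

\section{Long times}\label{sec:long.times}

The bound \eqref{e:upper} has no prefactor that grows with $t$. For
this reason it survives the KPZ scaling, and it excludes any
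oscillation of $S(t,\cdot)$ on scales shorter than $t^{2/3}$ in the
limit. By that bound, $S(t,\cdot)$ has a continuous version for
$t\geq1$, and we use this version. Recall that $\ell_t=2^{1/3}t^{2/3}$
and put
$$
f_t(y)=\ell_t\,S(t,\ell_ty),\qquad y\in\bbr.
$$

\begin{theorem}\label{t:local.limit}
The functions $f_t$, $t\geq1$, and $\fk$ extend to entire functions,
and for every $\rho>0$
\begin{equation}\label{e:strip}
\lim_{t\to\infty}\ \sup_{|{\rm Im}\,z|\leq\rho}
\bigl|f_t(z)-\fk(z)\bigr|=0.
\end{equation}
In particular, for every $j\geq0$ the $j$th derivative of $f_t$
converges to that of $\fk$ uniformly on $\bbr$.
\end{theorem}

\begin{proof}
We begin with the standard argument for weak convergence. Let
$\sigma_t(x)=\Var h(t,x)$. By Fact 1 and \eqref{e:hopf.cole},
$h(t,x)-B(y)$ has the law of $h(t,x-y)$. Hence
$$
\sigma_t(x-y)=\sigma_t(x)+|y|-2E\bigl[h(t,x)B(y)\bigr].
$$
Integrate this against $\psi'(x)\varphi'(y)$ and compare with
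\eqref{e:two.point}. We see that $\sigma_t''=2S(t,\cdot)$ in the sense
of distributions. Equivalently, $f_t=g_t''/4$, where
$g_t(y)=(2/\ell_t)\sigma_t(\ell_ty)$.

By Facts 2 and 3, the random variables in Fact 4 have fourth moments
that are bounded uniformly over $t\geq1$ and over $y$ in a bounded set.
So $g_t\to g$ pointwise and locally boundedly, and $f_t\to\fk$ in the
sense of distributions. The probability densities $f_t$ form a tight
family by \eqref{e:annealed}. Therefore they converge weakly to a
probability measure, which equals $\fk$ as a distribution. Their
characteristic functions $\chi_t(\kappa)=\hS(t,\kappa/\ell_t)$ converge
pointwise to its characteristic function $\chi$.

For $t\geq1$,
$$
t\,\omega(\kappa/\ell_t)
=\min\bigl(2^{-1/2}|\kappa|^{3/2},\,
2^{-4/9}t^{1/9}|\kappa|^{4/3}\bigr)\geq\tfrac12\omega(\kappa).
$$
By part (a) of Theorem \ref{t:modes}, the functions $|\chi_t|$, and
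hence also $|\chi|$, are bounded by $Ce^{-c\omega(\kappa)}$. This bound
decays faster than any exponential, so the Fourier inversion integrals
define entire extensions of $f_t$ and $\fk$. Furthermore,
$$
\sup_{|{\rm Im}\,z|\leq\rho}\bigl|f_t(z)-\fk(z)\bigr|
\leq\frac1{2\pi}\int e^{\rho|\kappa|}
\bigl|\chi_t(\kappa)-\chi(\kappa)\bigr|\,d\kappa,
$$
which tends to zero by dominated convergence. The statement about the
derivatives follows from Cauchy's estimates.
\end{proof}

Combining Theorem \ref{t:local.limit} with \eqref{e:two.point}, we
obtain the long-time tail of the correlation between two fixed local
averages of the slope.

\begin{corollary}\label{c:tail}
Let $\varphi$ and $\psi$ be test functions, and let $x_t\in\bbr$
satisfy $x_t/\ell_t\to y\in\bbr$ as $t\to\infty$. Then
$$
\lim_{t\to\infty}t^{2/3}E\bigl[(\tau_{x_t}u_t)(\psi)\,u_0(\varphi)\bigr]
=2^{-1/3}\fk(y)\int\varphi(x)\,dx\int\psi(x)\,dx.
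$$
\end{corollary}

\begin{thebibliography}{17}

\bibitem[Alberts et~al.(2022)]{ajrs:2022}
{\sc T.~Alberts, C.~Janjigian, F.~Rassoul-Agha {\rm and}
T.~Sepp\"al\"ainen} (2022): The Green's function of the parabolic
Anderson model and the continuum directed polymer.
\newblock arXiv:2208.11255.

\bibitem[Alberts et~al.(2014)]{akq:2014}
{\sc T.~Alberts, K.~Khanin {\rm and} J.~Quastel} (2014): The continuum
directed random polymer.
\newblock {\em Journal of Statistical Physics\/} 154:305--326.

\bibitem[Baik et~al.(2014)]{bfp:2014}
{\sc J.~Baik, P.~Ferrari {\rm and} S.~P\'ech\'e} (2014): Convergence of
the two-point function of the stationary TASEP.
\newblock In {\em Singular Phenomena and Scaling in Mathematical
Models\/}. Springer, Cham, pp. 91--110.

\bibitem[Bal\'azs et~al.(2011)]{bqs:2011}
{\sc M.~Bal\'azs, J.~Quastel {\rm and} T.~Sepp\"al\"ainen} (2011):
Fluctuation exponent of the KPZ/stochastic Burgers equation.
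\newblock {\em Journal of the American Mathematical Society\/}
24:683--708.

\bibitem[Bertini and Giacomin(1997)]{bertini:giacomin:1997}
{\sc L.~Bertini {\rm and} G.~Giacomin} (1997): Stochastic Burgers and
KPZ equations from particle systems.
\newblock {\em Communications in Mathematical Physics\/} 183:571--607.

\bibitem[Borodin et~al.(2015)]{bcfv:2015}
{\sc A.~Borodin, I.~Corwin, P.~Ferrari {\rm and} B.~Vet\H{o}} (2015):
Height fluctuations for the stationary KPZ equation.
\newblock {\em Mathematical Physics, Analysis and Geometry\/} 18,
article 20.

\bibitem[Colaiori and Moore(2001)]{colaiori:moore:2001}
{\sc F.~Colaiori {\rm and} M.~Moore} (2001): Stretched exponential
relaxation in the mode-coupling theory for the Kardar--Parisi--Zhang
equation.
\newblock {\em Physical Review E\/} 63:057103.

\bibitem[Corwin and Ghosal(2020)]{corwin:ghosal:2020}
{\sc I.~Corwin {\rm and} P.~Ghosal} (2020): KPZ equation tails for
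general initial data.
\newblock {\em Electronic Journal of Probability\/} 25, paper 66.

\bibitem[Forster et~al.(1977)]{fns:1977}
{\sc D.~Forster, D.~Nelson {\rm and} M.~Stephen} (1977): Large-distance
and long-time properties of a randomly stirred fluid.
\newblock {\em Physical Review A\/} 16:732--749.

\bibitem[Funaki and Quastel(2015)]{funaki:quastel:2015}
{\sc T.~Funaki {\rm and} J.~Quastel} (2015): KPZ equation, its
renormalization and invariant measures.
\newblock {\em Stochastic Partial Differential Equations: Analysis and
Computations\/} 3:159--220.

\bibitem[Gu and Komorowski(2023)]{gu:komorowski:2023}
{\sc Y.~Gu {\rm and} T.~Komorowski} (2023): Another look at the
Bal\'azs--Quastel--Sepp\"al\"ainen theorem.
\newblock {\em Transactions of the American Mathematical Society\/}
376:2947--2962.

\bibitem[Kardar et~al.(1986)]{kpz:1986}
{\sc M.~Kardar, G.~Parisi {\rm and} Y.-C.~Zhang} (1986): Dynamic
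scaling of growing interfaces.
\newblock {\em Physical Review Letters\/} 56:889--892.

\bibitem[Katzav and Schwartz(2004)]{katzav:schwartz:2004}
{\sc E.~Katzav {\rm and} M.~Schwartz} (2004): Numerical evidence for
stretched exponential relaxations in the Kardar--Parisi--Zhang
equation.
\newblock {\em Physical Review E\/} 69:052603.

\bibitem[Kraichnan(1964)]{kraichnan:1964}
{\sc R.~Kraichnan} (1964): Kolmogorov's hypotheses and Eulerian
turbulence theory.
\newblock {\em Physics of Fluids\/} 7:1723--1734.

\bibitem[O'Connell and Warren(2016)]{oconnell:warren:2016}
{\sc N.~O'Connell {\rm and} J.~Warren} (2016): A multi-layer extension
of the stochastic heat equation.
\newblock {\em Communications in Mathematical Physics\/} 341:1--33.

\bibitem[Pr\"ahofer and Spohn(2004)]{prahofer:spohn:2004}
{\sc M.~Pr\"ahofer {\rm and} H.~Spohn} (2004): Exact scaling functions
for one-dimensional stationary KPZ growth.
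\newblock {\em Journal of Statistical Physics\/} 115:255--279.

\bibitem[Schwartz and Edwards(2002)]{schwartz:edwards:2002}
{\sc M.~Schwartz {\rm and} S.~Edwards} (2002): Stretched exponential in
non-linear stochastic field theories.
\newblock {\em Physica A\/} 312:363--368.

\end{thebibliography}
\end{document}
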